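\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\DB}{\underline{\mathcal{O}}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sort}{\operatorname{sort}}

\title{Inequalities for products of $K$--theoretic Schur $Q$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

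\begin{document}

\begin{abstract}
We compare products of the $GQ$ functions of Ikeda and Naruse, which represent the Schubert classes in the $K$--theory of the Lagrangian Grassmannian. We prove that every coefficient of $GQ_\lambda\cdot GQ_\mu$ weakly increases when the parts of $\lambda$ and $\mu$ are shared more evenly between the two factors. In particular, $GQ_{\lambda\vee\mu}GQ_{\lambda\wedge\mu}-GQ_\lambda GQ_\mu$ is $GQ$--positive. The proof shows that a product is determined by the set of limits of secants between two Schubert varieties, and describes this set by rank conditions.

The same inequalities hold in quantum cohomology. From this we deduce the cell transfer conjecture of Lam and Pylyavskyy for arbitrary skew Schur $Q$-functions.
\end{abstract}

\maketitle

\section{Introduction}

The results of this paper are statements about symmetric functions, but both the questions and the proofs come from the geometry of the Lagrangian Grassmannian. Its Schubert classes multiply like Schur $Q$-functions in cohomology~\cite{Pr} and like $GQ$ functions in $K$--theory~\cite{IN}. For strict partitions $\lambda$ and $\mu$, write
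\begin{equation}\label{eq:c}
GQ_\lambda\cdot GQ_\mu=\sum_{\kappa\ \mathrm{strict}}\beta^{|\kappa|-|\lambda|-|\mu|}\,c_{\lambda\mu}^{\kappa}\,GQ_\kappa .
\end{equation}
The integers $c_{\lambda\mu}^\kappa$ are non-negative by a theorem of Brion~\cite{Br1}, and Buch and Ravikumar computed them when $\mu$ is a single row~\cite{BR}. Arroyo, Hamaker, Hawkes and Pan proposed to study them through Type C $K$--Stanley symmetric functions, which they showed include all skew $GQ$ functions~\cite{AHHP}. Arroyo has since confirmed their conjectural rule in the Pieri case~\cite{Ar}, and Marberg has proved that these functions are $GQ$--positive~\cite{Mar}. Here we ask how the products~\eqref{eq:c} compare with one another.

For the ordinary Grassmannian this question has a long history. Let $\lambda\vee\mu$ and $\lambda\wedge\mu$ be the union and intersection of two diagrams. Lam, Postnikov and Pylyavskyy~\cite{LPP}, building on~\cite{RS}, proved that $s_{\lambda\vee\mu}s_{\lambda\wedge\mu}-s_\lambda s_\mu$ and its skew analogue are Schur positive. This settled several conjectures, among them the sorting conjecture of~\cite{FFLP}. Thomas and Yong conjectured a $K$--theoretic version~\cite{TY}, which Guo, Kang, Liu and Xiong recently proved~\cite{GKLX}. For shifted shapes, Lam and Pylyavskyy conjectured the corresponding inequalities for Schur $Q$-functions~\cite{LP}. To our knowledge these have remained open, even for straight shapes.

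\subsection{Balancing and positivity}
We identify a strict partition with its set of parts.

\begin{definition}\label{d:balance}
A pair $(\lambda',\mu')$ of strict partitions is \defn{more balanced} than $(\lambda,\mu)$, written $(\lambda,\mu)\preceq(\lambda',\mu')$, if the two pairs have the same multiset of parts and
\[
\bigl|\,\#(\lambda'\cap I)-\#(\mu'\cap I)\,\bigr|\ \le\ \bigl|\,\#(\lambda\cap I)-\#(\mu\cap I)\,\bigr|
\]
for every interval $I$ of positive integers.
\end{definition}

This condition is modeled on Skandera's criterion for inequalities between products of minors~\cite{Sk}. Our main result is the following.

\begin{theorem}\label{t:main}
If $(\lambda,\mu)\preceq(\lambda',\mu')$, then $c_{\lambda\mu}^\kappa\le c_{\lambda'\mu'}^\kappa$ for every strict partition $\kappa$.
\end{theorem}

List the parts of $\lambda$ and $\mu$ together in weakly decreasing order. Let $\sort_1(\lambda,\mu)$ and $\sort_2(\lambda,\mu)$ be the strict partitions formed by the entries in odd and in even positions.

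\begin{corollary}\label{c:join}
For all strict partitions $\lambda$ and $\mu$, the differences
\[
GQ_{\lambda\vee\mu}GQ_{\lambda\wedge\mu}-GQ_\lambda GQ_\mu
\quad\text{and}\quad
GQ_{\sort_1(\lambda,\mu)}GQ_{\sort_2(\lambda,\mu)}-GQ_\lambda GQ_\mu
\]
are $\mathbb N[\beta]$--linear combinations of $GQ$ functions.
\end{corollary}

The same geometry controls Gromov--Witten invariants. Let $\sigma_\lambda$ denote a Schubert class in the small quantum cohomology ring of $\mathrm{LG}(n,2n)$.

\begin{theorem}\label{t:quantum}
If $(\lambda,\mu)\preceq(\lambda',\mu')$ and all parts are at most $n$, then $\sigma_{\lambda'}\sigma_{\mu'}-\sigma_\lambda\sigma_\mu$ is a non-negative combination of the classes $q^d\sigma_\kappa$.
\end{theorem}

Every product of two skew Schur $Q$-functions occurs inside a quantum product for large $n$. In this way we obtain the cell transfer conjecture of~\cite{LP} in full.

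\begin{theorem}\label{t:skew}
For shifted skew shapes $\lambda/\rho$ and $\mu/\tau$, the difference
\[
Q_{(\lambda\vee\mu)/(\rho\vee\tau)}\,Q_{(\lambda\wedge\mu)/(\rho\wedge\tau)}-Q_{\lambda/\rho}\,Q_{\mu/\tau}
\]
is Schur $Q$--positive. The same holds with $\vee$ and $\wedge$ replaced by $\sort_1$ and $\sort_2$.
\end{theorem}

To prove Theorem~\ref{t:main}, we degenerate a product of two Schubert varieties to a cone $C(\lambda,\mu)$ in the tangent bundle, and show that $C(\lambda,\mu)\subseteq C(\lambda',\mu')$ as sets. An inclusion of sets does not usually give an inequality in $K$--theory, and the components of these cones need not be normal. We show that the product is nevertheless computed by the Du Bois complex of the cone, which depends only on the underlying set. A relative form of Brion's vanishing argument~\cite{Br1} then finishes the proof.

The strategy of comparing two products by degeneration, and the use of the affine Grassmannian for this purpose, appear in Type A in~\cite{GKLX}. Our degeneration is an open part of the fusion of Mirkovi\'c--Vilonen cycles studied in~\cite{AK,BKK}.

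\subsection*{Paper structure}
Section~\ref{s:background} collects background. In Section~\ref{s:sums} we study sums of local models of Schubert varieties, which is the combinatorial core of the paper. Section~\ref{s:cones} applies this to the cones $C(\lambda,\mu)$, and Section~\ref{s:compare} proves Theorem~\ref{t:main}. Theorems~\ref{t:quantum} and~\ref{t:skew} are proved in Section~\ref{s:skew}. Section~\ref{s:final} lists what remains open.

\section{Background}\label{s:background}

We work over $\C$ and write $[n]=\{1,\dots,n\}$. Closed subsets carry their reduced structure.

\subsection{Strict partitions}
For $p\ge1$, let $h_\lambda(p)$ be the number of parts of $\lambda$ that are at least $p$. These numbers are the lengths of the diagonals of the shifted diagram. So $\lambda\subseteq\nu$ as diagrams if and only if $h_\lambda\le h_\nu$, and
\[
h_{\lambda\vee\mu}=\max(h_\lambda,h_\mu),\qquad h_{\lambda\wedge\mu}=\min(h_\lambda,h_\mu).
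\]
Put $\delta=h_\lambda-h_\mu$ and $\delta'=h_{\lambda'}-h_{\mu'}$. Then $(\lambda,\mu)\preceq(\lambda',\mu')$ means
\begin{equation}\label{eq:delta}
h_\lambda+h_\mu=h_{\lambda'}+h_{\mu'}\quad\text{and}\quad|\delta'(i)-\delta'(j)|\le|\delta(i)-\delta(j)|\ \text{ for all } i,j .
\end{equation}
For $(\lambda',\mu')=(\lambda\vee\mu,\lambda\wedge\mu)$ we have $\delta'=|\delta|$. For the sorted pair, $\delta'$ is the remainder of $\delta$ modulo $2$. Both satisfy~\eqref{eq:delta}, so Corollary~\ref{c:join} follows from Theorem~\ref{t:main}.

\begin{lemma}\label{l:numerical}
Let $H_{\lambda\mu}(i,j)=\max\bigl(h_\lambda(i)+h_\mu(j),\,h_\lambda(j)+h_\mu(i)\bigr)$. If $(\lambda,\mu)\preceq(\lambda',\mu')$, then $H_{\lambda'\mu'}\le H_{\lambda\mu}$ and $\lambda'\vee\mu'\subseteq\lambda\vee\mu$.
\end{lemma}

\begin{proof}
We have $2H_{\lambda\mu}(i,j)=(h_\lambda+h_\mu)(i)+(h_\lambda+h_\mu)(j)+|\delta(i)-\delta(j)|$, which gives the first claim. The second follows because $H_{\lambda\mu}(i,j)=h_{\lambda\vee\mu}(i)$ for large $j$.
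\end{proof}

\subsection{The Lagrangian Grassmannian}
Let $e_1,\dots,e_n,f_1,\dots,f_n$ be a symplectic basis of $\C^{2n}$, let $X=\mathrm{LG}(n,2n)$ and let $G=\mathrm{PSp}_{2n}$. Let $B\subset G$ be the Borel subgroup fixing the subspaces $F_p=\langle e_p,\dots,e_n\rangle$. From now on all strict partitions are subsets of $[n]$, and $\nu^c=[n]\setminus\nu$.

Each $B$--orbit in $X$ contains exactly one of the points $\Lambda_\nu=\langle e_a,f_c: a\in\nu,\ c\in\nu^c\rangle$. The closure of $B\Lambda_\lambda$ is the \defn{Schubert variety}
\[
X^\lambda=\{\Lambda\in X:\dim(\Lambda\cap F_p)\ge h_\lambda(p)\text{ for all }p\in[n]\}.
\]
It has codimension $|\lambda|$. Schubert varieties in any flag variety have rational singularities~\cite{Br1}. The classes $\cO^\lambda=[\cO_{X^\lambda}]$ form a basis of $K(X)$, and by~\cite{IN},
\begin{equation}\label{eq:K}
\cO^\lambda\cdot\cO^\mu=\sum_{\kappa_1\le n}(-1)^{|\kappa|-|\lambda|-|\mu|}c_{\lambda\mu}^\kappa\,\cO^\kappa .
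\end{equation}

Coefficients in this basis can be extracted on Bott--Samelson varieties~\cite{Br1,Br2}. For each $\kappa$ there are a smooth projective variety $M$ of dimension $|\kappa|$, a morphism $\phi:M\to X$ and a simple normal crossing divisor $\partial\subset M$ with two properties. First, $\partial$ is the support of an ample effective divisor. Second,
\begin{equation}\label{eq:extract}
\text{the coefficient of $\cO^\kappa$ in $\xi\in K(X)$ is }\chi\bigl(M,\phi^*\xi\otimes\cO(-\partial)\bigr).
\end{equation}

\subsection{Du Bois complexes}
For a reduced scheme $Y$ of finite type, write $\DB_Y$ for the Du Bois complex $\underline\Omega^0_Y$, an object of the bounded derived category of coherent sheaves. For $Z\subseteq Y$ closed there is an exact triangle $\DB_{Y,Z}\to\DB_Y\to\DB_Z$. We use the following standard properties; see~\cite{DuB,Kov} and~\cite[Ch.~6]{Ko2}.
\begin{itemize}
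\item[(D1)] These complexes are contravariant in $Y$ and commute with smooth base change. The natural map $\cO_Y\to\DB_Y$ is an isomorphism if $Y$ has rational singularities or is a simple normal crossing divisor.
\item[(D2)] If $\sigma:Y'\to Y$ is proper and is an isomorphism over $Y\setminus Z$, then $\DB_{Y,Z}\cong R\sigma_*\DB_{Y',\sigma^{-1}Z}$. In particular there is a Mayer--Vietoris triangle for a union of two closed subsets.
\end{itemize}
Let $\mathbb D$ denote Grothendieck duality, so that $\mathbb D(\cO_Y)=\omega_Y[\dim Y]$ for $Y$ smooth.

\begin{lemma}\label{l:degrees}
If $\dim(Y\setminus Z)\le e$, then $\mathbb D(\DB_{Y,Z})$ has no cohomology sheaves in degrees less than $-e$.
\end{lemma}

\begin{proof}
For closed $Z'\supseteq Z$ there is a triangle $\DB_{Y,Z'}\to\DB_{Y,Z}\to\DB_{Z',Z}$. By stratifying, we may therefore assume $Y\setminus Z$ is smooth and irreducible, of dimension $e'\le e$. Resolve its closure by $\pi:\widetilde Y\to Y$, an isomorphism over $Y\setminus Z$, so that $D=\pi^{-1}Z$ has simple normal crossings. Then $\DB_{Y,Z}\cong R\pi_*\cO(-D)$ by (D2), and the dual of this is $R\pi_*\omega_{\widetilde Y}(D)[e']$.
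\end{proof}

We also need a form of Koll\'ar's theorem.

\begin{lemma}[{\cite[Thm.~7.1]{Ko1}}]\label{l:kollar}
Let $f:Y\to Z$ be a surjective projective morphism of quasi-projective varieties, with $Y$ smooth. If $Z$ has rational singularities and the general fiber is irreducible and unirational, then $Rf_*\cO_Y=\cO_Z$.
\end{lemma}

The cited theorem is stated for projective varieties. To deduce this form, resolve $Z$, blow up $Y$ so that it maps to the resolution, and compactify both.

\section{Sums of Rank Varieties}\label{s:sums}

\subsection{Local models}
Fix $\nu$. Let $E=\langle e_a:a\in\nu\rangle$ and $E_p=E\cap F_p$, with $E_{n+1}=0$. Let $K_p\subseteq E^*$ be the annihilator of $E_p$. Then $0=K_1\subseteq\dots\subseteq K_{n+1}=E^*$, and $\dim K_{p+1}/K_p$ is $1$ for $p\in\nu$ and $0$ otherwise. Define the vector space
\[
N=\Sym^2E^*\oplus\bigoplus_{c\in\nu^c}E^*/K_c .
\]
For $x=(s,(\varphi_c))\in N$ and $1\le p\le q\le n+1$, put
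\[
W_p(x)=K_p+\operatorname{im}(s)+\langle\varphi_c:c<p\rangle,\qquad \rk_{p,q}(x)=\dim\bigl((W_p(x)+K_q)/K_q\bigr).
\]
This rank is weakly increasing in $p$ and weakly decreasing in $q$. It satisfies $\rk_{p,n+1}=0$ and
\begin{equation}\label{eq:steps}
\rk_{p,q}\le\rk_{p,q+1}+\mathbf 1_{q\in\nu},\qquad \rk_{p,q}\le\rk_{p-1,q}+\mathbf 1_{p-1\notin\nu}\quad(p>1).
\end{equation}

The Lagrangians transverse to $\Lambda_{\nu^c}$ are the graphs $\Lambda(y)$ of symmetric bilinear forms $y$ on $\Lambda_\nu$. So they form a vector space $U_\nu$, open in $X$. Setting $s=y|_{E\times E}$ and $\varphi_c=y(\cdot,f_c)|_{E_c}$ defines a linear surjection $U_\nu\to N$, $y\mapsto x$. The vector of $\Lambda(y)$ over $u\in\Lambda_\nu$ lies in $F_p$ exactly when $u\in E_p$, $s(u,\cdot)=0$ and $\varphi_c(u)=0$ for all $c<p$. Hence
\begin{equation}\label{eq:chart}
\dim(\Lambda(y)\cap F_p)=h_\nu(p)-\rk_{p,p}(x).
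\end{equation}
For $\lambda\subseteq\nu$, put $r_\lambda=h_\nu-h_\lambda\ge 0$. Then $X^\lambda\cap U_\nu$ is the preimage of the cone
\[
Y_\lambda=\{x\in N:\rk_{p,p}(x)\le r_\lambda(p)\text{ for all }p\in[n]\}.
\]

\subsection{Lists of intervals}
To add two such cones, we place them in a family that is closed under sums.

\begin{definition}
Let $\cI=([a_j,b_j])_{j\in J}$ be a finite list of intervals in $[n]$, and let $m_\cI(p,q)$ be the number of $j$ with $a_j\le p$ and $q\le b_j$. The \defn{rank variety} of $\cI$ is
\[
Z(\cI)=\{x\in N:\rk_{p,q}(x)\le m_\cI(p,q)\text{ for }1\le p\le q\le n\}.
\]
\end{definition}

Let $P(\cI)$ be the vector space of pairs $(u,\gamma)$, where $u_j\in K_{b_j+1}$ for $j\in J$, and $\gamma_{cj}\in\C$ for $c\in\nu^c$ and $j\in J$, with $\gamma_{cj}=0$ unless $c\ge a_j-1$. Define $\Psi:P(\cI)\to N$ by
\[
\Psi(u,\gamma)=\Bigl(\sum_{j:\,a_j=1}u_j^2,\ \Bigl(\sum_j\gamma_{cj}u_j\Bigr)_{c\in\nu^c}\Bigr).
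\]
We have $W_p(\Psi(u,\gamma))\subseteq K_p+\langle u_j:a_j\le p\rangle$, so $\Psi$ maps into $Z(\cI)$. The map $\Psi$ is invariant under \defn{sign changes}, which negate $u_j$ and all the $\gamma_{cj}$ for $j$ in a subset of $J$.

\begin{lemma}\label{l:param}
The image of $\Psi$ is dense in $Z(\cI)$. The irreducible components of a general fiber of $\Psi$ are unirational, and sign changes permute them transitively.
\end{lemma}

\begin{proof}
Call $\cI$ \defn{reduced} if the $b_j$ are distinct elements of $\nu$, and the numbers $a_j-1$ with $a_j>1$ are distinct elements of $\nu^c$.

\smallskip
\noindent\textbf{Step 1: It suffices to treat reduced lists.}
If $\cI$ is not reduced, one of the following moves applies to some $j$ and produces a list $\cI'$ of smaller total length.
\begin{itemize}
\item[(R1)] If $b_j\notin\nu$, decrease $b_j$ by one.
\item[(R2)] If $b_j=b_k\in\nu$ and $a_k\le a_j$ for some $k\ne j$, decrease $b_j$ by one.
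\item[(L1)] If $a_j-1\in\nu$, increase $a_j$ by one.
\item[(L2)] If $a_j-1=a_k-1\in\nu^c$ and $b_j\le b_k$ for some $k\neq j$, increase $a_j$ by one.
\end{itemize}

We claim $Z(\cI')=Z(\cI)$. An (R) move lowers $m_\cI$ only at the pairs $(p,b_j)$ with $p\ge a_j$. At these pairs $m_{\cI'}(p,b_j)\ge m_\cI(p,b_j+1)+\mathbf 1_{b_j\in\nu}$. An (L) move lowers $m_\cI$ only at the pairs $(a_j,q)$ with $q\le b_j$. At these pairs $m_{\cI'}(a_j,q)\ge m_\cI(a_j-1,q)+\mathbf 1_{a_j-1\notin\nu}$. By~\eqref{eq:steps}, the new conditions already hold on $Z(\cI)$.

For (R1) and (L1) we have $P(\cI')=P(\cI)$. For (R2) and (L2), $P(\cI')$ is the hyperplane $u_j(e_{b_j})=0$ or $\gamma_{a_j-1,j}=0$, respectively. In these cases let a one-dimensional connected group $\Gamma$ act on $P(\cI)$ as follows.
\begin{itemize}
\item In (R2) with $a_j=1$, apply the same element of $\mathrm{SO}_2$ to $(u_j,u_k)$ and to each $(\gamma_{cj},\gamma_{ck})$.
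\item In (R2) with $a_j>1$, let $\theta\in\C$ act by $u_j\mapsto u_j+\theta u_k$ and $\gamma_{ck}\mapsto\gamma_{ck}-\theta\gamma_{cj}$.
\item In (L2), let $\theta\in\C$ act by $u_k\mapsto u_k-\theta u_j$ and $\gamma_{cj}\mapsto\gamma_{cj}+\theta\gamma_{ck}$.
\end{itemize}
In each case $\Gamma$ preserves $\Psi$ and is normalized by sign changes, and $\Gamma\cdot P(\cI')$ is dense in $P(\cI)$. So the two images have the same closure, and a general fiber for $\cI$ is the closure of $\Gamma$ times the fiber for $\cI'$. Thus the lemma for $\cI'$ implies the lemma for $\cI$.

If a move makes an interval empty, its coordinates no longer affect $\Psi$, because $K_c=K_{c+1}$ for $c\in\nu^c$. We may then discard it.

\smallskip
\noindent\textbf{Step 2: Density for reduced lists.}
Put $W_p^\circ=K_p+\langle e_{b_j}^*:a_j\le p\rangle$. Since the $b_j$ are distinct, $x\in Z(\cI)$ if and only if
\begin{equation}\label{eq:flagranks}
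\dim(W_p(x)+K_q)\le\dim(W^\circ_p+K_q)\quad\text{for all }p,q.
\end{equation}
Here the conditions with $q<p$ repeat the condition with $q=p$. Let $B_E\subseteq\mathrm{GL}(E)$ be the stabilizer of $K_\bullet$, and let $\Omega$ be the closure of $B_EW^\circ_\bullet$ in the variety of partial flags in $E^*$.

Form a matrix whose $p$th block consists of $\dim E$ columns spanning $W_p(x)$. The conditions~\eqref{eq:flagranks} on such block matrices define a matrix Schubert variety, which is irreducible~\cite{Fu}. For a general member, the spans of the initial blocks form a flag in $B_EW_\bullet^\circ$. Since $\Omega$ is complete, it follows that~\eqref{eq:flagranks} holds if and only if some $W_\bullet\in\Omega$ has $W_p(x)\subseteq W_p$ for all $p$.

So $Z(\cI)$ is the image of the vector bundle over $\Omega$ with fibers
\[
V(W_\bullet)=\Sym^2W_1\oplus\bigoplus_{c\in\nu^c}W_{c+1}/K_c ,
\]
and $B_E\cdot V(W^\circ_\bullet)$ is dense in it. By completing squares, a general $s\in\Sym^2W_1^\circ$ equals $\sum_{a_j=1}u_j^2$ for a basis of $W_1^\circ$ with $u_j\in K_{b_j+1}$. Taking $u_j=e^*_{b_j}$ for the other $j$, we see that a general point of $V(W_\bullet^\circ)$ is in the image of $\Psi$. This image is $B_E$--stable, so it is dense.

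\smallskip
\noindent\textbf{Step 3: Fibers for reduced lists.}
It suffices to work in the dense open set $P^\circ\subseteq P(\cI)$ where $u_j(e_{b_j})\neq0$ for all $j$, and $\gamma_{a_j-1,j}\ne0$ whenever $a_j>1$. For $(u,\gamma)\in P^\circ$ with image $x$, induction on $p$ gives
\begin{equation}\label{eq:span}
W_p(x)=K_p+\langle u_j:a_j\le p\rangle .
\end{equation}
Fix $x=(s,(\varphi_c))\in\Psi(P^\circ)$. Taken in decreasing order of $b_j$, the vectors $u_j$ with $a_j=1$ are determined by $s$ up to sign. Fix these signs. We choose the remaining coordinates by going through $c\in\nu^c$ in increasing order.

If no interval begins at $c+1$, the $\gamma_{cj}$ range over the solutions of
\[
\sum_{a_j\le c}\gamma_{cj}u_j\equiv\varphi_c \pmod{K_c}.
\]
If the $k$th interval begins at $c+1$, the $\gamma_{cj}$ with $a_j\le c$ range over the solutions of the same congruence modulo $K_{b_k+1}$. Then $\gamma_{ck}$ is any non-zero scalar, and $u_k$ is determined modulo $K_c$.

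By~\eqref{eq:span}, these linear systems are solvable and their ranks depend only on $x$. So for each choice of signs we get an open subset of a tower of affine bundles. This is an irreducible rational variety.
\end{proof}

\begin{lemma}\label{l:rational}
The variety $Z(\cI)$ has rational singularities.
\end{lemma}

\begin{proof}
Let $\widetilde N$ be the space of tuples $(\tilde s,(\tilde\varphi_c)_{c\in\nu^c})$, where $\tilde s$ is a symmetric form on $\Lambda_\nu$ and the $\tilde\varphi_c\in\Lambda_\nu^*$ are linearly independent. Restriction gives a smooth surjection $\widetilde N\to N$. In the symplectic space $\Lambda_\nu\oplus\Lambda_\nu^*$, consider the isotropic flags
\[
L_p=\{(u,\tilde s(u,\cdot)):\tilde\varphi_c(u)=0\text{ for }c<p\},\qquad A_q=E_q\oplus\operatorname{Ann}(E).
\]
The flag $A_\bullet$ is fixed, while $L_\bullet$ defines a smooth map from $\widetilde N$ to a Type C partial flag variety. For $p\le q$ we have $\dim(L_p\cap A_q)=h_\nu(q)-\rk_{p,q}$.

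The preimage of $Z(\cI)$ in $\widetilde N$ is therefore also the preimage of a union of Schubert varieties. It is irreducible by Lemma~\ref{l:param}, so it is the preimage of one of them. Rational singularities are preserved by smooth pullback and descend along smooth surjections.
\end{proof}

\begin{proposition}\label{p:sum}
Let $\lambda,\mu\subseteq\nu$, and let $Z_\nu(\lambda,\mu)$ be the closure of $Y_\lambda+Y_\mu$ in $N$.
\begin{enumerate}
\item[(a)] $Z_\nu(\lambda,\mu)$ has rational singularities.
\item[(b)] The general fiber of the addition map $Y_\lambda\times Y_\mu\to Z_\nu(\lambda,\mu)$ is irreducible and unirational.
\item[(c)] If $(\lambda,\mu)\preceq(\lambda',\mu')$, then $\lambda',\mu'\subseteq\nu$ and $Z_\nu(\lambda,\mu)\subseteq Z_\nu(\lambda',\mu')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cI_\lambda$ list the maximal intervals of the sets $\{p:r_\lambda(p)\ge k\}$ for $k\ge1$. Then $m_{\cI_\lambda}(p,q)=\min_{p\le i\le q}r_\lambda(i)$. Since $\rk_{p,q}\le\rk_{i,i}$ for $p\le i\le q$, we get $Z(\cI_\lambda)=Y_\lambda$.

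Let $\cI$ be the concatenation of $\cI_\lambda$ and $\cI_\mu$. Its map $\Psi$ factors as
\[
P(\cI)=P(\cI_\lambda)\times P(\cI_\mu)\longrightarrow Y_\lambda\times Y_\mu\xrightarrow{\ +\ }N,
\]
where the first map is dominant and invariant under sign changes. Lemma~\ref{l:param} now gives (b) and shows that $Z_\nu(\lambda,\mu)=Z(\cI)$. Then (a) is Lemma~\ref{l:rational}. Finally,
\[
m_\cI(p,q)=\min_{i,j\in[p,q]}\bigl(r_\lambda(i)+r_\mu(j)\bigr)=\min_{i,j\in[p,q]}\bigl(h_\nu(i)+h_\nu(j)-H_{\lambda\mu}(i,j)\bigr),
\]
so (c) follows from Lemma~\ref{l:numerical}.
\end{proof}

\section{Secant Cones}\label{s:cones}

\subsection{The degeneration}
Let $t:\cD\to\A^1$ be the deformation of $X\times X$ to the normal cone of the diagonal. It is a smooth family, equal to $X\times X\times\C^*$ over $t\ne0$, and its special fiber is the tangent bundle $TX$. Over $U_\nu\times U_\nu$ it is $U_\nu\times U_\nu\times\A^1$, where the point $(x,v,t)$ lies over $(x,x+tv)$.

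\begin{definition}
Let $\cY(\lambda,\mu)$ be the closure of $X^\lambda\times X^\mu\times\C^*$ in $\cD$. The \defn{secant cone} $C(\lambda,\mu)$ is the set $\cY(\lambda,\mu)\cap TX$.
\end{definition}

Both sets are $B$--stable. The secant cone lies over $X^\lambda\cap X^\mu=X^{\lambda\vee\mu}$ and has pure dimension
\[
e=2\dim X-|\lambda|-|\mu|.
\]

Let $\nu\supseteq\lambda\vee\mu$. Over $U_\nu\times U_\nu$, the variety $\cY(\lambda,\mu)$ is the product of an affine space with
\[
\cY_\nu=\overline{\{(x,v,t)\in N\times N\times\C^*:x\in Y_\lambda,\ x+tv\in Y_\mu\}}\subseteq N\times N\times\A^1 .
\]
Since $Y_\lambda$ and $Y_\mu$ are cones, $\cY_\nu$ is stable under scaling $(x,t)$ with $v$ fixed. Its intersection with $\{x=0,\ t=0\}$ therefore equals its projection to the $v$ coordinate, which is the closure of $Y_\mu-Y_\lambda$. As $-Y_\lambda=Y_\lambda$, this says
\begin{equation}\label{eq:vertex}
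\cY_\nu\cap\{x=0,\ t=0\}=Z_\nu(\lambda,\mu).
\end{equation}

\begin{proposition}\label{p:inclusion}
If $(\lambda,\mu)\preceq(\lambda',\mu')$, then $C(\lambda,\mu)\subseteq C(\lambda',\mu')$.
\end{proposition}

\begin{proof}
By $B$--stability it suffices to compare the fibers over the points $\Lambda_\nu$ with $\nu\supseteq\lambda\vee\mu$. Apply~\eqref{eq:vertex} and Proposition~\ref{p:sum}(c).
\end{proof}

\begin{example}
Let $n=2$ and $\nu=(2,1)$, so $N$ is the space of symmetric $2\times2$ matrices. Here $Y_{(2)}=\{x_{12}=x_{22}=0\}$ and $Y_{(1)}=\{\det x=0\}$. In this chart,
\[
C((2),(1))=\{x_{12}=x_{22}=x_{11}v_{22}=0\}.
\]
One of its two components is $\{x=0\}=C((2,1),\varnothing)$, in agreement with $Q_2Q_1=Q_{21}+2Q_3$. The cone $C((1),(1))$ is irreducible, but it is singular along the divisor $\{x=0\}$ and so is not normal.
\end{example}

\subsection{Singularities of the degeneration}
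Let $Y$ be an irreducible variety and $t$ a non-zero section of a line bundle on $Y$, with zero set $Y_0$. Choose a resolution $\pi:\widetilde Y\to Y$ such that the divisor $D$ of $\pi^*t$ has simple normal crossing support.

\begin{definition}
The pair $(Y,t)$ is \defn{mild} if the three natural maps
\begin{equation}\label{eq:mild}
\DB_Y\to R\pi_*\cO_{\widetilde Y},\qquad \DB_{Y_0}\to R\pi_*\cO_{D_{\mathrm{red}}},\qquad R\pi_*\cO_D\to R\pi_*\cO_{D_{\mathrm{red}}}
\end{equation}
are isomorphisms.
\end{definition}

The direct images in~\eqref{eq:mild} do not depend on $\pi$. So mildness is a local condition, and by (D1) it can be checked after a smooth surjective base change. It holds away from $Y_0$ if $Y\setminus Y_0$ has rational singularities.

\begin{lemma}\label{l:cone}
Let $V$ and $N$ be vector spaces, and let $Y\subseteq V\times N$ be a closed irreducible subvariety that is stable under scaling $V$. Let $t\in V^*$ be non-zero on $Y$. Put $Z=Y\cap(\{0\}\times N)$, and let $\overline Y\subseteq\mathbb P(V)\times N$ be the projectivization of $Y$. Suppose that $Y\setminus Z$ is mild, that $Z$ has rational singularities, and that the general fiber of $\overline Y\to Z$ is irreducible and unirational. Then $Y$ is mild.
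\end{lemma}

\begin{proof}
Let $\bar t$ be the section of $\cO(1)$ given by $t$. Since $Y\setminus Z$ is a $\C^*$--bundle over $\overline Y$, the pair $(\overline Y,\bar t)$ is mild. Let $Y'$ be the total space of $\cO(-1)$ on $\overline Y$. The natural map $\sigma:Y'\to Y$ is projective and is an isomorphism over $Y\setminus Z$. The preimage $\sigma^{-1}Z$ is the zero section $\overline Y$.

We first show that $Y'$ is mild. Working locally on $\overline Y$, we may take $Y'=\overline Y\times\A^1$ and $t=y\bar t$, where $y$ is the coordinate on $\A^1$. Resolve $Y'$ by the product of a resolution of $\overline Y$ with $\A^1$, and consider the three maps in~\eqref{eq:mild}.
\begin{itemize}
\item The first is an isomorphism by smooth base change.
\item The set $Y_0'$ is the union of $\overline Y_0\times\A^1$ and $\overline Y\times\{0\}$, which meet in $\overline Y_0$. The corresponding maps for these three sets are isomorphisms, so the second map is one by Mayer--Vietoris.
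\item The ideals $\cO(-D)\subseteq\cO(-D_{\mathrm{red}})$ are $y$ times the pullbacks of the corresponding ideals for $\overline Y$. So they have the same derived direct image, and the third map is an isomorphism.
\end{itemize}

Next apply Lemma~\ref{l:kollar} to a resolution of $\overline Y$, mapping to $Z$. Since $\overline Y$ is mild and $\DB_Z=\cO_Z$, we find that $\DB_Z\to R\sigma_*\DB_{\overline Y}$ is an isomorphism. Together with (D2) for the pairs $(Y,Z)$ and $(Y_0,Z)$, this gives
\[
\DB_Y\cong R\sigma_*\DB_{Y'}\quad\text{and}\quad\DB_{Y_0}\cong R\sigma_*\DB_{Y'_0}.
\]
A resolution of $Y'$ is also one of $Y$. So the maps~\eqref{eq:mild} for $Y$ are obtained by applying $R\sigma_*$ to those for $Y'$.
\end{proof}

\begin{theorem}\label{t:mild}
For all $\lambda$ and $\mu$, the pair $(\cY(\lambda,\mu),t)$ is mild.
\end{theorem}

\begin{proof}
The locus $t\neq0$ has rational singularities, so it is mild. We prove mildness near the points of $C(\lambda,\mu)$ over the orbit $B\Lambda_\nu$ by induction on $|\nu|$. By $B$--stability it suffices to show that $\cY_\nu$ is mild.

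Consider a point $(x,v,t)$ of $\cY_\nu$ outside the set~\eqref{eq:vertex}. If $t=0$, then $x\ne0$, so some $\rk_{p,p}(x)$ is positive. By~\eqref{eq:chart}, the point then lies over an orbit $B\Lambda_{\nu'}$ with $|\nu'|<|\nu|$. Hence $\cY_\nu\setminus Z_\nu(\lambda,\mu)$ is mild by induction.

Now apply Lemma~\ref{l:cone}, with $V=N\times\A^1$ the space of pairs $(x,t)$. The dense open set $\bar t\ne0$ of the projectivization is $Y_\lambda\times Y_\mu$, and it maps to $Z_\nu(\lambda,\mu)$ by subtraction. So the remaining hypotheses are Proposition~\ref{p:sum}(a) and (b).
\end{proof}

Let $\pi:\widetilde\cY\to\cY(\lambda,\mu)$ be a resolution as above. Define coherent sheaves on $\cD$ by
\[
\omega(\lambda,\mu)=\pi_*\omega_{\widetilde\cY},\qquad\cW(\lambda,\mu)=\omega(\lambda,\mu)/t\,\omega(\lambda,\mu).
\]

\begin{corollary}\label{c:injection}
If $(\lambda,\mu)\preceq(\lambda',\mu')$, there is an injective map of $\cO_\cD$--modules $\cW(\lambda,\mu)\to\cW(\lambda',\mu')$.
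\end{corollary}

\begin{proof}
Write $C=C(\lambda,\mu)$ and $C'=C(\lambda',\mu')$. Both have dimension $e$. Theorem~\ref{t:mild} gives $\DB_C\cong R\pi_*\cO_D$. Since $D$ is the divisor of the function $t$, we have $\omega_D\cong\omega_{\widetilde\cY}/t\,\omega_{\widetilde\cY}$. Duality and Grauert--Riemenschneider vanishing therefore give
\[
\mathbb D(\DB_C)\cong R\pi_*\omega_D[e]\cong\cW(\lambda,\mu)[e],
\]
and likewise for $C'$. By Proposition~\ref{p:inclusion} there is a triangle $\DB_{C',C}\to\DB_{C'}\to\DB_C$. Its dual gives a map $\cW(\lambda,\mu)\to\cW(\lambda',\mu')$ whose kernel is the cohomology sheaf of $\mathbb D(\DB_{C',C})$ in degree $-e-1$. This vanishes by Lemma~\ref{l:degrees}.
\end{proof}

\section{Comparing Structure Constants}\label{s:compare}

We now recover $c_{\lambda\mu}^\kappa$ by applying a left exact functor to $\cW(\lambda,\mu)$. Fix $\kappa$, and let $M$, $\phi$ and $\partial$ be as in~\eqref{eq:extract}.

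Let $t:\mathcal G\to\A^1$ be the deformation of $G$ to the normal cone of the identity. Its special fiber is the Lie algebra $\mathfrak g$. The map $X\times G\to X\times X$ sending $(\Lambda,g)$ to $(\Lambda,g\Lambda)$ extends to a map $X\times\mathcal G\to\cD$ over $\A^1$. On special fibers this is the surjection of vector bundles $X\times\mathfrak g\to TX$, so the extended map is smooth.

Put $S=G\times\mathcal G$. Composing with the map $M\times G\to X$ sending $(m,g)$ to $g\phi(m)$, we get
\[
\Phi:M\times S\to\cD .
\]
Since $G$ acts transitively on $X$, the map $\Phi$ is smooth. So is its restriction to $M'\times S$ for any intersection $M'$ of components of $\partial$. Let $\mathrm{pr}:M\times S\to S$ be the projection and $\omega_\Phi$ the relative canonical bundle. For a coherent sheaf $\mathcal F$ on $\cD$, define
\[
\mathsf H(\mathcal F)=\mathrm{pr}_*\bigl(\Phi^*\mathcal F\otimes\omega_\Phi(\partial)\bigr)_\eta ,
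\]
where $\eta$ is the generic point of the divisor $G\times\mathfrak g\subset S$. This is a finitely generated module over the discrete valuation ring $\cO_{S,\eta}$, which has uniformizer $t$. The functor $\mathsf H$ is left exact and does not depend on $\lambda$ or $\mu$.

\begin{proposition}\label{p:length}
The module $\mathsf H(\cW(\lambda,\mu))$ has length $c_{\lambda\mu}^\kappa$.
\end{proposition}

\begin{proof}
Let $\mathcal M=(M\times S)\times_\cD\widetilde\cY$, with projection $\psi:\mathcal M\to M\times S$. Then $\mathcal M$ is smooth, $\psi$ is projective and birational onto its image, and $\psi^*\partial$ is a simple normal crossing divisor. Flat base change and Grauert--Riemenschneider vanishing give
\[
R\psi_*\omega_{\mathcal M}=\Phi^*\omega(\lambda,\mu)\otimes\omega_\Phi .
\]

Let $A$ be an ample effective divisor on $M$ with support $\partial$. Then $\psi^*A$ is nef and big relative to $\mathrm{pr}\circ\psi$, and $\lceil\epsilon\,\psi^*A\rceil=\psi^*\partial$ for small rational $\epsilon>0$. By relative Kawamata--Viehweg vanishing~\cite[Thm.~1-2-3]{KMM}, the sheaf $\omega_{\mathcal M}(\psi^*\partial)$ has no higher direct images on $S$. Hence
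\[
0\to\mathsf H(\omega(\lambda,\mu))\xrightarrow{\ t\ }\mathsf H(\omega(\lambda,\mu))\to\mathsf H(\cW(\lambda,\mu))\to0
\]
is exact. So $\mathsf H(\omega(\lambda,\mu))$ is free, and its rank $r$ is the length we want.

We compute $r$ at a general point $s\in S$. The fiber $\mathcal M_s$ is empty or smooth of dimension $d=|\kappa|-|\lambda|-|\mu|$. The vanishing above and Serre duality give
\[
r=\chi\bigl(\mathcal M_s,\omega_{\mathcal M_s}(\psi^*\partial)\bigr)=(-1)^d\chi\bigl(\mathcal M_s,\cO(-\psi^*\partial)\bigr).
\]
Since $X^\lambda\times X^\mu$ has rational singularities, $R\psi_*\cO_{\mathcal M_s}$ is the derived pullback of $\cO_{X^\lambda\times X^\mu}$ along a map $(g_1\phi,g_2\phi):M\to X\times X$ with $g_1,g_2\in G$. Its class is $\phi^*(\cO^\lambda\cdot\cO^\mu)$, because $G$ acts trivially on $K(X)$. Now~\eqref{eq:K} and~\eqref{eq:extract} give $r=c_{\lambda\mu}^\kappa$.
\end{proof}

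\begin{proof}[Proof of Theorem~\ref{t:main}]
Choose $n$ at least as large as every part of $\lambda$, $\mu$ and $\kappa$. Apply $\mathsf H$ to the injection of Corollary~\ref{c:injection}, and compare lengths using Proposition~\ref{p:length}.
\end{proof}

\section{Quantum Products and Skew Shapes}\label{s:skew}

\subsection{Quantum cohomology}
Let $\Gr$ be the affine Grassmannian of $G$, with $G[[z]]$--orbits $\Gr^\zeta$; see~\cite{MV,Zhu}. We identify $\Gr$ with the group of based polynomial loops in a maximal compact subgroup. This gives $H_*(\Gr)$ its commutative Pontryagin product. For the minuscule coweight $\varpi$ we have $\Gr^\varpi=X$.

The Beilinson--Drinfeld Grassmannian for the points $z=0$ and $z=t$ is a family over $\A^1$ with general fiber $\Gr\times\Gr$ and special fiber $\Gr$. The closure $\overline\cD$ of $X\times X\times\C^*$ in it is projective over $\A^1$, with special fiber $\overline{\Gr^{2\varpi}}$. Removing the boundary of $\Gr^{2\varpi}$ leaves the orbit of the section $(z(z-t))^\varpi$ under loops that are regular at $0$ and $t$. As $\varpi$ is minuscule, this orbit parametrizes maps from the divisor $z(z-t)=0$ to $X$. It is therefore $\cD$.

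\begin{lemma}\label{l:fusion}
The closure of $C(\lambda,\mu)$ in $\Gr$ has homology class $[X^\lambda]\cdot[X^\mu]$.
\end{lemma}

\begin{proof}
Let $\overline C$ be the cycle cut out by $t$ on the closure of $\cY(\lambda,\mu)$ in $\overline\cD$. Consider the continuous map $X\times X\times\A^1\to\overline\cD$ sending $(g_1,g_2,t)$ to $g_1(z)g_2(z-t)$. It is the identity for $t=1$ and is loop multiplication for $t=0$. So $\overline C$ has class $[X^\lambda]\cdot[X^\mu]$.

Next we show that no component of $\overline C$ lies in the boundary. Let $S_\theta$ denote the semi-infinite orbits for $B$, and let $\mathrm{ht}$ be the pairing with half the sum of the positive roots. If $\theta$ is the coweight of the point $\Lambda_\lambda$, then $X^\lambda\subseteq\overline{S_\theta}$ and $\dim X^\lambda=\mathrm{ht}(\varpi+\theta)$. Define $\theta'$ from $\mu$ in the same way. Then $\overline C$ lies in $\overline{S_{\theta+\theta'}}$ by~\cite[\S6]{MV}, and it has pure dimension $\mathrm{ht}(2\varpi+\theta+\theta')$. For $\zeta<2\varpi$, the set $\Gr^\zeta\cap\overline{S_{\theta+\theta'}}$ has dimension at most $\mathrm{ht}(\zeta+\theta+\theta')$ by~\cite[Thm.~3.2]{MV}, which is smaller.

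Finally, the multiplicity of a component of $C(\lambda,\mu)$ in $\overline C$ is the length of $R\pi_*\cO_D$ at its generic point. This is $1$ by Theorem~\ref{t:mild}.
\end{proof}

For a set $\lambda\subseteq[n]$, put $\lambda^*=\{n+1-p:p\in\lambda\}$ and $\lambda^\dagger=(\lambda^c)^*$.

\begin{proof}[Proof of Theorem~\ref{t:quantum}]
By Proposition~\ref{p:inclusion} and Lemma~\ref{l:fusion}, the difference $[X^{\lambda'}][X^{\mu'}]-[X^\lambda][X^\mu]$ is the class of an effective cycle in the neutral component $\Gr_0$. It is therefore a non-negative combination of Schubert classes~\cite{KN}.

Let $W_n$ be the group of signed permutations, and let $\widetilde S_n$ be the affine Weyl group of its subgroup $S_n$. The theorem of Peterson, Lam and Shimozono~\cite[Thm.~10.21]{LS} gives a graded ring homomorphism $H_*(\Gr_0)\to QH^*(X)[q^{-1}]$. It kills the Schubert class indexed by $x$ unless $x$ has minimal length in $x\widetilde S_n$. In that case it sends this class to a power of $q$ times the Schubert class indexed by the image of $x$ in $W_n/S_n$.

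Let $\iota$ be the non-trivial element of length zero in the extended affine Weyl group. It acts on $H_*(\Gr)$ as multiplication by a point class, so $[X^\lambda][X^\mu]=[\iota X^\lambda][\iota X^\mu]$. The Schubert variety $\iota X^\lambda\subset\Gr_0$ is indexed by $x=\iota w\iota^{-1}$, where $w\in W_n$ is the Grassmannian element of shape $\lambda^c$.

Since $\iota$ normalizes $\widetilde S_n$, the element $x$ is minimal in its coset. The linear part of $\iota$ reverses and negates the coordinates, so the image of $x$ in $W_n/S_n$ has shape $\lambda^\dagger$. Thus $[\iota X^\lambda]$ maps to $q^{-\ell(\lambda^c)}\sigma_{\lambda^\dagger}$, where the exponent is forced by the grading.

We conclude that $\sigma_{\lambda'^\dagger}\sigma_{\mu'^\dagger}-\sigma_{\lambda^\dagger}\sigma_{\mu^\dagger}$ has non-negative coefficients. The theorem follows because $\dagger$ is an involution that preserves $\preceq$.
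\end{proof}

\subsection{Skew shapes}
We recall some identities from~\cite[III.8]{Mac}. Put $Q(z)=\sum_{r\ge0}Q_rz^r$ and
\[
\Delta(z)=\prod_{i<j}\frac{1-z_j/z_i}{1+z_j/z_i},\qquad\Theta(z,w)=\prod_{i,j}\frac{1+z_iw_j}{1-z_iw_j}.
\]
Then $Q_\lambda=[z^\lambda]\,\Delta(z)\prod_iQ(z_i)$ and $P_\lambda=2^{-\ell(\lambda)}Q_\lambda$. Let $f^\perp$ be the adjoint of multiplication by $f$ for the form making $\{P_\lambda\}$ and $\{Q_\lambda\}$ dual bases. Then $Q_{\lambda/\rho}=P_\rho^\perp Q_\lambda$, and
\begin{equation}\label{eq:perp}
\prod_jQ(w_j)^\perp\prod_iQ(z_i)=\Theta(z,w)\prod_iQ(z_i).
\end{equation}

We use two results of Kresch and Tamvakis~\cite{KT}. By Schur's Pfaffian identity, their quantum Giambelli formula can be written
\begin{equation}\label{eq:giambelli}
\sigma_\alpha=[u^\alpha]\,\Delta(u)\prod_i\bigl(1+\sigma_1u_i+\dots+\sigma_nu_i^n+\tfrac q2u_i^{n+1}\bigr).
\end{equation}
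Their quantum Pieri rule shows that $\sigma_{n+1-r}\,\sigma_\alpha$ has degree at most one in $q$. The coefficient of $q\sigma_\kappa$ in it is the coefficient of $Q_\kappa$ in $P_r^\perp Q_\alpha$.

The next lemma is a shifted analogue of a special case of Koike's formula for products of rational characters of $\mathrm{GL}_n$~\cite{Koi}.

\begin{lemma}\label{l:mixed}
Let $n>|\lambda|+|\mu|+|\rho|+|\tau|$. The coefficient of $Q_\kappa$ in $Q_{\lambda/\rho}Q_{\mu/\tau}$ equals the coefficient of $q^{\ell(\rho)+\ell(\tau)}\sigma_\kappa$ in $\sigma_{\lambda\cup\tau^*}\,\sigma_{\mu\cup\rho^*}$.
\end{lemma}

\begin{proof}
Put $x(z)=\sum_{r=0}^n\sigma_rz^r$ and $y(w)=\frac12+\sum_{r=1}^ny_rw^r$, where $y_r=q^{-1}\sigma_{n+1-r}$. In~\eqref{eq:giambelli}, use the variable $z_i$ for the part $\lambda_i$ and $1/w_j$ for the part $n+1-\tau_j$. This gives
\begin{equation}\label{eq:mixed}
q^{-\ell(\tau)}\sigma_{\lambda\cup\tau^*}=[z^\lambda w^\tau]\ \Delta(z)\Delta(w)\,\Theta(z,w)^{-1}\prod_ix(z_i)\prod_jy(w_j).
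\end{equation}
Only terms of degree at most $|\lambda|$ in $\prod_i x(z_i)$, and at most $|\tau|$ in $\prod_j y(w_j)$, contribute here. There is a similar formula for $\mu\cup\rho^*$ in variables $z',w'$.

Let $\Pi$ be the linear map sending $\sigma_\kappa$ to $Q_\kappa$, and $q^d\sigma_\kappa$ to zero for $d\ne0$. By the Pieri rule, multiplication by $y_r$ never raises the power of $q$, and the part that preserves it acts as $P_r^\perp$. So for $s_1+\dots+s_l\le n$,
\[
\Pi(y_{r_1}\cdots y_{r_k}\,\sigma_{s_1}\cdots\sigma_{s_l})=P_{r_1}^\perp\cdots P_{r_k}^\perp(Q_{s_1}\cdots Q_{s_l}).
\]

Apply $\Pi$ to the product of the two expressions~\eqref{eq:mixed}. Each $x(z)$ becomes $Q(z)$, and each $y(w)$ becomes the operator $\frac12Q(w)^\perp$ acting on the whole product. By~\eqref{eq:perp}, the factors $\Theta(z,w)^{-1}$ and $\Theta(z',w')^{-1}$ cancel. What remains is the coefficient of $z^\lambda w^\tau z'^\mu w'^\rho$ in
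\[
2^{-\ell(\rho)-\ell(\tau)}\,\Delta(z)\Delta(w')\Theta(z,w')\prod_iQ(z_i)\cdot\Delta(z')\Delta(w)\Theta(z',w)\prod_iQ(z_i').
\]
By~\eqref{eq:perp} again, this is $(P_\rho^\perp Q_\lambda)(P_\tau^\perp Q_\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:skew}]
Take $n$ as in Lemma~\ref{l:mixed}. For $1\le p\le n+1$ we have
\[
h_{\lambda\cup\tau^*}(p)-h_{\mu\cup\rho^*}(p)=\ell(\tau)-\ell(\rho)+g(p),
\]
where $g(p)=(h_\lambda-h_\mu)(p)+(h_\rho-h_\tau)(n+2-p)$. For each $p$, at most one of the two summands of $g(p)$ is non-zero.

Replacing $(\lambda,\mu)$ and $(\rho,\tau)$ by their joins and meets therefore replaces $g$ by $|g|$. Sorting both pairs replaces $g$ by its remainder modulo $2$. In either case the multiset of parts is unchanged, so by~\eqref{eq:delta} the new pair is more balanced than $(\lambda\cup\tau^*,\mu\cup\rho^*)$. The result follows from Theorem~\ref{t:quantum} and Lemma~\ref{l:mixed}.
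\end{proof}

\begin{example}
Take $\lambda/\rho=(3)/\varnothing$ and $\mu/\tau=(2)/(1)$. The proof compares $\sigma_{(n,3)}\sigma_2$ with $\sigma_3\sigma_{(n,2)}$. Their coefficients of $q$ are $2\sigma_4+\sigma_{31}$ and $2\sigma_4+2\sigma_{31}$. Correspondingly, $Q_{(3)/(1)}Q_2-Q_3Q_{(2)/(1)}=Q_{31}$.
\end{example}

\section{Concluding Remarks}\label{s:final}

\subsection{}
We have proved Theorems~\ref{t:quantum} and~\ref{t:skew} only in cohomology. We do not know whether Theorem~\ref{t:skew} holds for skew $GQ$ functions. By~\cite{AHHP}, this would be an inequality between products of Type C $K$--Stanley symmetric functions. A first step would be to extend Theorem~\ref{t:mild} to the boundary of $\overline\cD$.

\subsection{}
Our proof expresses $c_{\lambda'\mu'}^\kappa-c_{\lambda\mu}^\kappa$ as the length of a cokernel, and gives no tableau rule for it. It would be interesting to find one. It would also be natural to compare the components of the secant cones with the Temperley--Lieb pfaffinants of~\cite{LP}, whose conjectured positivity we have not addressed.

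\subsection{}
The arguments of Sections~\ref{s:cones} and~\ref{s:compare} need only Proposition~\ref{p:sum} and the fact that Schubert varieties are cones in the charts $U_\nu$. The latter holds in every cominuscule flag variety. So a skew-symmetric version of Proposition~\ref{p:sum} for joins and meets would give the corresponding inequality for $GP$ functions.

\begin{thebibliography}{99}

\bibitem{AK} J. Anderson and M. Kogan. The algebra of Mirkovi\'c--Vilonen cycles in type A. \emph{Pure Appl. Math. Q.} 2, 2006.

\bibitem{Ar} J. Arroyo. Pieri rule for GQs computed via strict decomposition tableaux. arXiv:2511.05734.

\bibitem{AHHP} J. Arroyo, Z. Hamaker, G. Hawkes, and J. Pan. Type C $K$-Stanley symmetric functions and Kra\'skiewicz--Hecke insertion. arXiv:2503.16641.

\bibitem{BKK} P. Baumann, J. Kamnitzer, and A. Knutson. The Mirkovi\'c--Vilonen basis and Duistermaat--Heckman measures. \emph{Acta Math.} 227, 2021.

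\bibitem{Br1} M. Brion. Positivity in the Grothendieck group of complex flag varieties. \emph{J. Algebra} 258, 2002.

\bibitem{Br2} M. Brion. Lectures on the geometry of flag varieties. In \emph{Topics in Cohomological Studies of Algebraic Varieties}, Birkh\"auser, 2005.

\bibitem{BR} A. S. Buch and V. Ravikumar. Pieri rules for the $K$-theory of cominuscule Grassmannians. \emph{J. Reine Angew. Math.} 668, 2012.

\bibitem{DuB} P. Du Bois. Complexe de de Rham filtr\'e d'une vari\'et\'e singuli\`ere. \emph{Bull. Soc. Math. France} 109, 1981.

\bibitem{FFLP} S. Fomin, W. Fulton, C.-K. Li, and Y.-T. Poon. Eigenvalues, singular values, and Littlewood--Richardson coefficients. \emph{Amer. J. Math.} 127, 2005.

\bibitem{Fu} W. Fulton. Flags, Schubert polynomials, degeneracy loci, and determinantal formulas. \emph{Duke Math. J.} 65, 1992.

\bibitem{GKLX} P. L. Guo, M. Kang, J. Liu, and R. Xiong. A proof of the Grothendieck join-meet positivity. arXiv:2610.34607.

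\bibitem{IN} T. Ikeda and H. Naruse. $K$-theoretic analogues of factorial Schur $P$- and $Q$-functions. \emph{Adv. Math.} 243, 2013.

\bibitem{KMM} Y. Kawamata, K. Matsuda, and K. Matsuki. Introduction to the minimal model problem. In \emph{Algebraic Geometry, Sendai, 1985}, Adv. Stud. Pure Math. 10, 1987.

\bibitem{Koi} K. Koike. On the decomposition of tensor products of the representations of the classical groups: by means of the universal characters. \emph{Adv. Math.} 74, 1989.

\bibitem{Ko1} J. Koll\'ar. Higher direct images of dualizing sheaves I. \emph{Ann. of Math.} 123, 1986.

\bibitem{Ko2} J. Koll\'ar. \emph{Singularities of the Minimal Model Program}. Cambridge University Press, 2013.

\bibitem{Kov} S. J. Kov\'acs. Rational, log canonical, Du Bois singularities: on the conjectures of Koll\'ar and Steenbrink. \emph{Compositio Math.} 118, 1999.

\bibitem{KT} A. Kresch and H. Tamvakis. Quantum cohomology of the Lagrangian Grassmannian. \emph{J. Algebraic Geom.} 12, 2003.

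\bibitem{KN} S. Kumar and M. V. Nori. Positivity of the cup product in cohomology of flag varieties associated to Kac--Moody groups. \emph{Int. Math. Res. Not.}, 1998.

\bibitem{LPP} T. Lam, A. Postnikov, and P. Pylyavskyy. Schur positivity and Schur log-concavity. \emph{Amer. J. Math.} 129, 2007.

\bibitem{LP} T. Lam and P. Pylyavskyy. Temperley--Lieb pfaffinants and Schur $Q$-positivity conjectures. \emph{Adv. Math.} 218, 2008.

\bibitem{LS} T. Lam and M. Shimozono. Quantum cohomology of $G/P$ and homology of affine Grassmannian. \emph{Acta Math.} 204, 2010.

\bibitem{Mac} I. G. Macdonald. \emph{Symmetric Functions and Hall Polynomials}, 2nd edition. Oxford University Press, 1995.

\bibitem{Mar} E. Marberg. Classical double Grothendieck transitions. arXiv:2512.19045.

\bibitem{MV} I. Mirkovi\'c and K. Vilonen. Geometric Langlands duality and representations of algebraic groups over commutative rings. \emph{Ann. of Math.} 166, 2007.

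\bibitem{Pr} P. Pragacz. Algebro-geometric applications of Schur $S$- and $Q$-polynomials. In \emph{Topics in Invariant Theory}, Lecture Notes in Math. 1478, Springer, 1991.

\bibitem{RS} B. Rhoades and M. Skandera. Kazhdan--Lusztig immanants and products of matrix minors. \emph{J. Algebra} 304, 2006.

\bibitem{Sk} M. Skandera. Inequalities in products of minors of totally nonnegative matrices. \emph{J. Algebraic Combin.} 20, 2004.

\bibitem{TY} H. Thomas and A. Yong. A jeu de taquin theory for increasing tableaux, with applications to $K$-theoretic Schubert calculus. \emph{Algebra Number Theory} 3, 2009.

\bibitem{Zhu} X. Zhu. An introduction to affine Grassmannians and the geometric Satake equivalence. In \emph{Geometry of Moduli Spaces and Representation Theory}, IAS/Park City Math. Ser. 24, 2017.

\end{thebibliography}
\end{document}
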